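# Vertex-minor-closed classes are polynomially χ-bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every graph $H$ there is an integer $d$ such that every graph $G$ with no vertex-minor isomorphic to $H$ satisfies $\chi(G)\le\omega(G)^d$. This answers a question of Kim, Kwon, Oum and Sivaraman. We deduce it from a structure theorem: every proper vertex-minor-closed class can be built from circle graphs and their complements by boundedly many rounds of vertex partitions and decompositions along cuts of bounded rank.

## 1. Introduction

Graphs are finite and simple, and classes are closed under isomorphism. *Local complementation* at a vertex $v$ produces the graph $G*v$ by complementing the subgraph induced on $N(v)$. A *vertex-minor* is obtained by local complementations and vertex deletions. A class is *proper* if it omits some graph. A *circle graph* is an intersection graph of chords of a circle.

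Kim, Kwon, Oum and Sivaraman [14] asked whether every proper vertex-minor-closed class is polynomially χ-bounded. We show that it is.

**Theorem A.** *For every graph $H$ there is an integer $d$ such that every graph $G$ with no vertex-minor isomorphic to $H$ satisfies $\chi(G)\le \omega(G)^d$.*

### Previous results

Davies [8] proved Geelen's conjecture that these classes are χ-bounded, and another derivation appears in [13]. This does not imply a polynomial bound, since χ-bounded classes need not be polynomially χ-bounded [5]. Chudnovsky and Oum [6] proved the Erdős–Hajnal property for these classes, which also follows from Theorem A.

Polynomial bounds were known in special cases:

- when $H$ is a cycle [14];
- when $H$ is any circle graph, by the theorem of Bonamy and Pilipczuk [2] on bounded rank-width and the grid theorem of Geelen, Kwon, McCarty and Wollan [11];
- for circle graphs, where Davies and McCarty [9] proved $\chi\le 7\omega^2$, and hence for classes built from them along cuts of bounded rank [2].

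The lower bounds in [2] show that $d$ must depend on $H$.

Geelen, McCarty and Wollan have announced a structure theorem for vertex-minors, described as forthcoming in [1]. Together with [2, 9], such a theorem would be expected to yield Theorem A. We use nothing from that programme. We prove instead a coarser structure theorem, which suffices for colouring.

### The structure theorem

A *$k$-decomposition* of $G$ is a rooted tree whose leaves are the vertices of $G$, with the following property. For each node $x$, the vertices in the set $V_x$ of leaves below $x$ have at most $k$ distinct neighbourhoods in $V(G)\setminus V_x$. A *transversal* at an internal node $x$ is a subset of $V_x$ containing at most one vertex of $V_y$ for each child $y$ of $x$.

For a hereditary class $\mathcal P$, define two classes.

- $\mathcal P^{(k)}$ consists of the graphs whose vertex set can be partitioned into at most $k$ sets, each inducing a member of $\mathcal P$.
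- $D_k(\mathcal P)$ consists of the graphs having a $k$-decomposition in which every transversal induces a member of $\mathcal P$.

Let $\mathcal K_0$ consist of the circle graphs and their complements, and put $\mathcal K_n=D_n(\mathcal K_{n-1}^{(n)})$. These classes increase with $n$, are hereditary, and are closed under complementation. Call a class *tame* if it is contained in some $\mathcal K_n$. Both operations above preserve tameness.

**Theorem B.** *Every proper vertex-minor-closed class is tame.*

*Proof of Theorem A from Theorem B.* It suffices to show that each $\mathcal K_n$ is polynomially χ-bounded.

For circle graphs we use [9]. The complement $G$ of a circle graph is represented by intervals, two being adjacent when they are disjoint or nested. Some $\omega(G)$ points meet all the intervals, and the intervals through one point induce a comparability graph. Hence $\chi(G)\le\omega(G)^2$.

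Passing to $\mathcal P^{(k)}$ multiplies a bound by $k$. For $D_k$, let $G\langle x\rangle$ be the graph on $V_x$ that retains only the edges between different children of $x$. Bonamy and Pilipczuk [2] proved that, for every hereditary polynomially χ-bounded class $\mathcal Q$, the graphs having a $k$-decomposition with all $G\langle x\rangle\in\mathcal Q$ are polynomially χ-bounded.

Number the neighbourhood classes of each child of $x$ from $1$ to $k$. The vertices with a given number induce in $G\langle x\rangle$ a graph obtained from a transversal by replacing vertices with stable sets. So if $f$ is a nondecreasing polynomial bound for $\mathcal P$, every induced subgraph of $G\langle x\rangle$ satisfies $\chi\le kf(\omega)$, and their theorem applies. ∎

### Method

A vertex is *odd on* a set if it has an odd number of neighbours in that set. A class $\mathcal H$ has the *extension property* if, for every $F\in\mathcal H$ and all nonempty $X_1,X_2\subseteq V(F)$, some graph in $\mathcal H$ is obtained from $F$ by adding one vertex that is odd on both $X_1$ and $X_2$.

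**Theorem C.** *A proper vertex-minor-closed class that is closed under disjoint unions and has the extension property contains only circle graphs.*

We prove Theorem C in Section 3. In Sections 4 and 5 we show that a counterexample to Theorem B would contain a subclass contradicting Theorem C.

## 2. Linear algebra

All matrices are over $\mathbb F_2$, and $[\,\cdot\,]$ denotes the indicator of a statement. A *matrix of $G$* is its adjacency matrix $A_G$ with an arbitrary diagonal. We use the standard inequality

$$\operatorname{rk}B[R,C]+\operatorname{rk}B[R',C']\ge \operatorname{rk}B[R\cap R',C\cup C']+\operatorname{rk}B[R\cup R',C\cap C'].\tag{1}$$

The *cut-rank* $\rho_G(X)=\operatorname{rk}A_G[X,V(G)\setminus X]$ is symmetric, submodular and invariant under local complementation [16]. For disjoint $Y,Z$, let $\kappa_G(Y,Z)$ be the minimum of $\rho_G(X)$ over $Y\subseteq X\subseteq V(G)\setminus Z$.

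Suppose $B=\begin{pmatrix}M&N\\N^T&Q\end{pmatrix}$ is a matrix of $G$ and $M=B[I,I]$ is nonsingular. Then the *principal pivot*

$$B*I=\begin{pmatrix}M^{-1}&M^{-1}N\\N^TM^{-1}&Q+N^TM^{-1}N\end{pmatrix}$$

is a matrix of a graph obtained from $G$ by local complementations. Indeed, it factors into pivots with $M=(1)$, which give $G*v$, and pivots with $M=\begin{pmatrix}0&1\\1&0\end{pmatrix}$, which give $G*u*v*u$.

To *eliminate* two distinct vertices $y,y'$, pivot on $\{y,y'\}$ and delete both. Here we take $M=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ if they are adjacent, and the identity otherwise. The result is a vertex-minor. Say that another vertex *distinguishes* $y,y'$ if it is adjacent to exactly one of them. Since $M^{-1}$ fixes $(1,1)^T$, we have the following rule.

> **(E)** If $u$ does not distinguish $y,y'$, then elimination changes the adjacency of $u$ and $v$ exactly when $u$ is adjacent to $y$ and $v$ distinguishes $y,y'$.

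**Observation 2.1.** *Suppose $G$ has vertices $v_1,\dots,v_n$ and a disjoint stable set $\{e_{ij}:i<j\}$, where the neighbours of $e_{ij}$ among $v_1,\dots,v_n$ are exactly $v_i,v_j$. Then every $n$-vertex graph is a vertex-minor of $G$.*

Indeed, local complementations at the $e_{ij}$ toggle the pairs $v_iv_j$ independently.

**Lemma 2.2.** *For every proper vertex-minor-closed class there is an integer $\lambda$ with the following property. Every set $X$ of distinct nonzero columns of a matrix of a graph in the class satisfies $|X|\le\lambda\operatorname{rk}X$. Moreover, $X$ can be partitioned into at most $\lambda$ linearly independent sets.*

*Proof.* Suppose the class omits an $n$-vertex graph. Geelen and Whittle [12] proved that simple binary matroids with no $M(K_{n+1})$ minor have at most $\lambda$ times as many elements as their rank, where $\lambda=\lambda(n)$. We show that the column matroid of a matrix $B$ of a graph in the class has no such minor.

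If it had one, the standard representation with respect to some column basis $I$ would contain the vertex–edge incidence matrix of $K_n$ in its non-basis columns. Since $B$ is symmetric, $M=B[I,I]$ is nonsingular. The non-basis columns of the standard representation form $M^{-1}N$, and $Q+N^TM^{-1}N=0$. Observation 2.1 now applies to the graph of $B*I$, a contradiction.

The inequality holds for every subset of $X$, so the partition exists by Edmonds' matroid partition theorem [10]. ∎

## 3. Proof of Theorem C

Fix a class $\mathcal H$ satisfying the hypotheses of Theorem C. Given $F\in\mathcal H$, we attach auxiliary vertices, called legs, to many copies of $F$. We then show that the legs locate the ends of a chord diagram for $F$.

### 3.1 Templates

A *template* consists of:

- disjoint finite sets $J$ (the *core*) and $L$ (the *legs*), with union $\Gamma$;
- the adjacency matrix $A$ of a graph on $\Gamma$;
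- a $\Gamma\times\Gamma$ matrix $E$ with $E[J,J]=0$.

Its *core graph* has adjacency matrix $A[J,J]$.

Choose $m$ and, for each $a\in L$, a linear order $\prec_a$ on $\{1,\dots,m\}$. The corresponding *realization* is the graph on $\{u_j:u\in\Gamma,\ 1\le j\le m\}$ given by

$$\operatorname{adj}(u_j,v_j)=A(u,v),\qquad \operatorname{adj}(u_j,v_i)=E(u,v)+[u=v\in L\text{ and }j\prec_u i]\quad(i<j).$$

A template is *admissible* if all its realizations lie in $\mathcal H$. Deleting legs preserves admissibility. Define

$$P(u,v)=A(u,v)+E(u,v)\quad(u\ne v),\qquad P(u,u)=0,$$

$$\gamma(u,v)=P(u,v)+P(v,u)+[u=v\in L].$$

Note that $P[J,J]=A[J,J]$.

**Lemma 3.1.** *Every nonempty $F\in\mathcal H$ is the core graph of an admissible template in which $P[J,L]$ has linearly independent rows.*

*Proof.* Put $J=V(F)$, and let $L$ be the set of nonempty subsets of $J$. Build a graph in $\mathcal H$ as follows. Start with isolated vertices $x_1,\dots,x_N$. For $j=1,\dots,N$ in turn:

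1. add a disjoint copy $\{c_j:c\in J\}$ of $F$;
2. for every $X\in L$ and all $i<i'$, use the extension property to add a vertex $y(X,j,i,i')$ that is odd on $X^j=\{c_j:c\in X\}$ and on $\{x_i,x_{i'}\}$.

There are no edges between different copies of $F$, and $y(X,j,i,i')$ has no neighbours in later copies.

By the product Ramsey theorem, we can pass to arbitrarily large index sets on which adjacency is homogeneous. That is, the adjacency of two vertices depends only on their kinds ($x$, an element of $J$, or an element of $L$), the order type of their $i$-indices, and the order type of their $j$-indices. There are finitely many such adjacency rules, so one occurs for arbitrarily large index sets. Fix it, and renumber the indices consecutively.

Fix $X\in L$ and write $y_{tj}=y(X,j,2t-1,2t)$. We claim that, for $j<j'$, the adjacency of $y_{tj}$ and $y_{t'j'}$ differs in the cases $t<t'$ and $t>t'$.

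Suppose not. Then the graph on $\{y_{tj}:t,j\le n\}$ has a matrix with entries $\alpha+\alpha'[t=t']+\alpha''[j=j']$, which has rank at most $2n+1$. Adding $x_1,\dots,x_{2n}$ and the first $n$ copies of $F$ gives a matrix of rank $O(n)$. Its $n^2$ columns $y_{tj}$ are distinct and nonzero. Indeed, $y_{tj}$ is odd on $\{x_{2s-1},x_{2s}\}$ exactly when $s=t$, and $j$ is the last index $h$ for which $y_{tj}$ is odd on $X^h$. For large $n$ this contradicts Lemma 2.2, proving the claim.

Fix an order on $L$. Given orders $\prec_X$, list the pairs $(X,j)$ first by $X$ and then by $\prec_X$. If $(X,j)$ is in position $t$, use $y(X,j,2t-1,2t)$ as the $j$th copy of the leg $X$. By homogeneity and the claim, these vertices and the copies of $F$ form the realizations of a single admissible template.

This template has $E[J,L]=0$. Hence $\sum_{c\in X}P(c,X)=1$ for every nonempty $X\subseteq J$, so the rows of $P[J,L]$ are independent. ∎

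**Lemma 3.2.** *Given an admissible template, each of the following produces another.*

1. *For a leg $a$, add a leg $a^+$ with $P(a^+,u)=0$ and $P(u,a^+)=\gamma(u,a)$ for all $u\in\Gamma$, keeping the old entries.*
2. *For a leg $a$, add a leg $a^-$ with $P(u,a^-)=0$ and $P(a^-,u)=\gamma(u,a)$ for all $u\in\Gamma$, keeping the old entries.*
3. *For $c\in J$, "complement at $c$": replace $P$ by*
$$P'(u,v)=P(u,v)+P(u,c)P(c,v)\qquad(u\ne v).\tag{2}$$
*This locally complements the core graph at $c$.*

*Proof.* For operation 1, take a realization with $2m$ copies in which all odd indices precede all even indices in $\prec_a$. The $j$th new copy consists of the old copy $2j-1$ together with $a_{2j}$, which plays the role of $a^+$. The orders on the odd and even indices are arbitrary, so this defines an admissible template. Its new entries include

$$A(u,a^+)=E(a^+,u)=E(a,u),\qquad E(u,a^+)=E(u,a)+[u=a],$$

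which give the stated values of $P$. For operation 2, use the old copy $2j$ together with $a_{2j-1}$.

For operation 3, take a realization with $2m-1$ copies, locally complement at every $c_l$, and keep the odd copies. The $c_l$ are pairwise nonadjacent, so their effects add. Consider $u_j,v_i$ with $i\le j$ both odd. The contributions from $l<i$ cancel in pairs, as do those from $l>j$. If $i<j$, an odd number of indices lie strictly between them. Hence

$$A'(u,v)=A(u,v)+A(u,c)A(c,v)\qquad(u\ne v),$$

$$E'(u,v)=E(u,v)+E(u,c)A(c,v)+E(u,c)E(c,v)+A(u,c)E(c,v).$$

Thus $E'[J,J]=0$, and adding the two formulas gives (2). ∎

### 3.2 A forbidden configuration

**Lemma 3.3.** *No admissible template has distinct $z\in\Gamma$ and $a_1,a_2,a_3\in L$ such that*

$$P(a_l,a_k)=0\quad(k<l),\qquad P(z,a_l)+\sum_{k<l}P(a_k,a_l)=1\quad(l=1,2,3).\tag{3}$$

*Proof.* Suppose otherwise. Let $<_1,<_2,<_3$ be arbitrary linear orders on $\{1,\dots,m\}$. Take a realization with $4m$ copies. Choose $\prec_{a_k}$ so that $4j-k$ and $4j$ are consecutive for each $j$, with these pairs ordered by $<_k$. Use the natural order for every other leg. Keep only the vertices

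$$z_{4j},\qquad y_{jk}=(a_k)_{4j},\qquad y'_{jk}=(a_k)_{4j-k}\qquad(1\le j\le m,\ 1\le k\le3).$$

Let $\beta$ be the bilinear form given by the adjacency matrix of this graph, and put $d_{jk}=y_{jk}+y'_{jk}$. Then $\beta(d_{jk},\cdot)$ vanishes on all vertices belonging to other values of $j$, and on $y'_{jl}$ for $l>k$. Also $\beta(d_{jk},u_{4j})=P(u,a_k)$ for $u\ne a_k$.

For each $j$, eliminate the pairs $y_{jk},y'_{jk}$ in the order $k=1,2,3$. We claim that adjacency is always given by $\beta$, provided that $z_{4j}$ is represented by its original vector plus the sum of the $y_{jk}$ already eliminated. Indeed, if this holds before a step, then (3) and the preceding paragraph show that $z_{4j}$ is the only remaining vertex distinguishing the pair. Rule (E) then gives the claim after the step.

We end with a graph on $m$ vertices, represented by the vectors $z_{4j}+y_{j1}+y_{j2}+y_{j3}$. For $i<j$ its adjacency is

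$$e+[j<_1i]+[j<_2i]+[j<_3i],$$

where $e$ is a constant. We can absorb $e$ by reversing $<_3$.

Recall that a permutation graph consists of the pairs on which two linear orders disagree. The first indicator describes an arbitrary permutation graph, suitably numbered. The sum of the other two describes an arbitrary permutation graph on the same vertex set. So $\mathcal H$ contains every symmetric difference of two permutation graphs.

Star forests are permutation graphs, and the $1$-subdivision of $K_n$ is an edge-disjoint union of two star forests. By Observation 2.1, $\mathcal H$ contains all graphs, a contradiction. ∎

**Lemma 3.4.** *In every admissible template:*

1. *The relation $\gamma(a,b)=1$ is an equivalence relation on $L$. For every $z\in\Gamma$, the function $\gamma(z,\cdot)$ is constant on each class.*
2. *$P$ vanishes between different classes. It linearly orders each class, with $a$ before $b$ when $P(a,b)=1$.*

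*Proof.* In each case we add legs successively by Lemma 3.2 and obtain a configuration $(z;a_1,a_2,a_3)$ satisfying (3). Note that $\gamma(u,a^+)=\gamma(u,a)$.

If $\gamma(a,b)=\gamma(z,a)=1$ and $\gamma(z,b)=0$, add $a_1=a^+$, then $a_2=b^+$, then another leg $a_3=a^+$. The three sums in (3) are $1$, $0+1$ and $1+1+1$. This proves the first assertion.

If legs $z,a$ lie in different classes and $P(z,a)=1$, use $(z;a,a^+,z^+)$. The sums are $1$, $0+1$ and $1+0+0$.

On each class $P$ is a tournament. If $P(z,a)=P(a,b)=P(b,z)=1$, use $(z;a,b,a^+)$. The sums are $1$, $0+1$ and $1+1+1$. So the tournament is transitive. ∎

Call these ordered classes *chains*. A chain $a_1,\dots,a_t$ has $t+1$ *gaps*, including one before $a_1$ and one after $a_t$. For $c\in J$, consider the sequence

$$0,\ P(c,a_1),\ \dots,\ P(c,a_t),\ \gamma(c,a_1).$$

Say that $c$ has an *end* in each gap at which this sequence changes value. Thus, counting the ends of $c$ on the chain of $a$ modulo $2$:

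- $P(c,a)$ counts those before $a$;
- $P(a,c)$ counts those after $a$;
- $\gamma(c,a)$ counts them all.

**Lemma 3.5.** *In an admissible template, each $c\in J$ has at most two ends in total.*

*Proof.* Add a leg $a^+$ to every chain, so that every end is followed by a leg. List the ends of $c$ chain by chain, in order along each chain. If there are at least three, let $a_l$ be the leg immediately after the $l$th end, for $l=1,2,3$.

Then $P(a_l,a_k)=0$ for $k<l$. If the $l$th end is the $h$th on its chain, the $l$th sum in (3), with $z=c$, is $h+(h-1)=1$. This contradicts Lemma 3.3. ∎

### 3.3 Recovering a chord diagram

A *system* consists of a graph $F$, a tournament $T$ on a set $L$, and sets $I_c\subseteq L$, for $c\in V(F)$, whose indicator vectors are linearly independent. To *flip at $c$*:

- replace $F$ by $F*c$;
- reverse all arcs of $T$ inside $I_c$;
- replace $I_d$ by $I_d\triangle I_c$ for every neighbour $d$ of $c$.

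The result is again a system.

**Lemma 3.6.** *If $T$ is transitive and remains so after every sequence of flips, then $F$ is a circle graph.*

*Proof.* Place $L$ on a line in the order $T$. Each $I_c$ is an interval, since otherwise flipping at $c$ creates a cyclic triangle. Regard $c$ as a chord with its ends in the two gaps bounding $I_c$. Two chords cross when their ends alternate. The intervals are nonempty and distinct, so two chords share at most one gap.

The following holds in every system reachable by flips:

> $(\ast)$ If $c,d$ use four distinct gaps, then they are adjacent exactly when they cross.

Indeed, if they cross and are nonadjacent, then $I_d$ is not an interval after $I_c$ is reversed. If they do not cross and are adjacent, then $I_c\triangle I_d$ is not an interval after that reversal.

If $c,d$ share a gap, exactly one of the two orders of their ends in it makes them cross. Choose the order that agrees with their adjacency. This defines a tournament on the ends in each gap. If all these tournaments are transitive, we have a chord diagram for $F$.

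Suppose that $d$ precedes $c$ and $c$ precedes $e$ in some gap. Draw these three chords with those ends in the order $d,c,e$, and let $F^\circ$ be their crossing graph. It agrees with $F$ on the pairs $cd$ and $ce$.

Reverse the part of the line strictly between the ends of $c$. The crossing graph becomes $F^\circ*c$. The order of $L$ and the sets spanned by the three chords become those of the system flipped at $c$.

The ends of $d$ and $e$ that shared a gap are now separated by $I_c$. Their other ends were in distinct gaps containing no end of $c$, and remain so. Hence $d,e$ now use four distinct gaps. By $(\ast)$, the graphs $F*c$ and $F^\circ*c$ agree on $de$. Therefore so do $F$ and $F^\circ$, which means that $d$ precedes $e$. ∎

*Proof of Theorem C.* It suffices to treat a connected graph $F\in\mathcal H$. Take a template from Lemma 3.1, and add legs $a^-$ and $a^+$ to every chain. Every core vertex now has one or two ends, and none lies in the first or last gap of a chain.

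We first describe complementation at $c\in J$. Cut the chains at the ends of $c$ into nonempty pieces $L_i$. By (2), the possibilities are:

| Ends of $c$ | Chains before | Chains after |
|---|---|---|
| two, on one chain | $L_1L_2L_3$ | $L_1L_2^{\rm rev}L_3$ |
| two, on different chains | $L_1L_2,\ L_3L_4$ | $L_1L_4,\ L_3L_2$ |
| one | $L_1L_2$ | $L_1,\ L_2$ |

Other chains are unchanged. The row and column of $c$ are unchanged, and in each case $c$ has two ends afterwards. Moreover,

$$\gamma'(d,a)=\gamma(d,a)+A(d,c)\gamma(c,a)\qquad(d\in J,\ a\in L).\tag{4}$$

*Reduction to two chains.* Suppose $c$ has ends on different chains $K,K'$. Then $\gamma(c,\cdot)=1$ on both. By Lemma 3.4, $\gamma'(d,\cdot)$ is constant on $L_1L_4$. So (4) shows that $\gamma(d,\cdot)$ takes the same value on $K$ and $K'$, for every $d\in J$. Thus a core vertex with exactly one end on either chain has its other end on the other.

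Such pairs $\{K,K'\}$ are therefore equal or disjoint. Call these pairs, and the remaining single chains, *blocks*. Every core vertex $d$ has all its ends in one block, and $\gamma(d,\cdot)$ is constant on each block.

Adjacent core vertices $c,d$ have their ends in the same block. Otherwise, complement at $c$. Then $d$ keeps its old ends. On the block of $c$, its row and column become those of $c$, giving it two more ends. This contradicts Lemma 3.5.

Since $F$ is connected, all ends lie in one block. Delete the other legs; the rows of $P[J,L]$ remain independent. At most two chains remain, so there are functions $g:L\to\mathbb F_2$ and $f:J\to\mathbb F_2$ with

$$\gamma(a,b)=1+g(a)+g(b),\qquad\gamma(c,a)=f(c)\qquad(a,b\in L,\ c\in J).\tag{5}$$

*The system.* For any admissible template satisfying (5), put

$$T(a,b)=P(a,b)+g(b)\quad(a\ne b),\qquad I_c=\{a\in L:P(c,a)=1\}.$$

By Lemma 3.4, $T$ is a transitive tournament: it lists the chain $g=0$ and then the reverse of the chain $g=1$.

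Complement at $c$, and write $w(a)=P(c,a)$, so that $P(a,c)=w(a)+f(c)$. By (2) and (4), condition (5) still holds with

$$g'=g+f(c)w,\qquad f'(d)=f(d)+A(d,c)f(c).$$

The new tournament is

$$T'(a,b)=P(a,b)+(w(a)+f(c))w(b)+g(b)+f(c)w(b)=T(a,b)+w(a)w(b).$$

Also, $I_d$ changes to $I_d\triangle I_c$ exactly for the neighbours $d$ of $c$. So complementation at $c$ flips the system at $c$. Every sequence of flips therefore leaves $T$ transitive, and $F$ is a circle graph by Lemma 3.6. ∎

## 4. Four lemmas

Throughout this section, $\mathcal C$ is a proper vertex-minor-closed class.

### 4.1 Pure pairs

Two disjoint vertex sets form a *pure pair* if they are complete or anticomplete to each other. We use the following published results.

- **Chudnovsky, Scott, Seymour and Spirkl [7].** For every $H$ there is $\varepsilon>0$ with the following property. Let $G$ have no induced subdivision of $H$, and let $m$ be a monotone subadditive set function with $m(\emptyset)=0$ and $m(V(G))=1$. Then some singleton or some neighbourhood has $m\ge\varepsilon$, or two anticomplete sets both have $m\ge\varepsilon$.
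- **Rödl [18].** For every $H$ and $\eta>0$ there is $\delta>0$ with the following property. Every graph $G$ with no induced $H$ has a set $W$ of at least $\delta|V(G)|$ vertices that induces maximum degree at most $\eta|W|$ in $G$ or in $\overline G$.
- **Bousquet, Lagoutte, Li, Parreau and Thomassé [4].** A hereditary class whose neighbourhood systems have unbounded VC-dimension contains all bipartite graphs, all split graphs, or all complements of bipartite graphs.
- **Standard VC theory [15].** Duals and bounded Boolean combinations preserve bounded VC-dimension. For any probability measure, a set system has an $\eta$-approximation and an $\eta$-net whose sizes are bounded in terms of $\eta$ and the VC-dimension.

**Lemma 4.1.** *There is a constant $C$, depending only on $\mathcal C$, with the following property. Let $G\in\mathcal C$, and call some vertex sets small, where singletons and subsets of small sets are small. If every pure pair has a small member, then $V(G)$ is a union of at most $C$ small sets.*

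*Proof.* Choose $H\notin\mathcal C$. Every subdivision of $H$ has $H$ as a vertex-minor. Also, for any $F$, the complement of the disjoint union $F+K_1$ has $F$ as a vertex-minor, by local complementation at the extra vertex. Hence neither $G$ nor $\overline G$ contains an induced subdivision of $H+K_1$. The same remark, Observation 2.1 and [4] show that neighbourhoods in $G$ and $\overline G$ have bounded VC-dimension.

We first find a constant $t$ such that:

> $(\dagger)$ For $G'\in\{G,\overline G\}$, every nonempty $X\subseteq V(G)$ is covered by at most $t$ sets, each either small or of the form $N_{G'}(v)$ with $v\in X$.

For $Y\subseteq X$, let $\psi(Y)$ be the least number of these sets that cover $Y$. Singletons and neighbourhoods in $G'[X]$ have $\psi\le1$, and so does one member of each anticomplete pair. Applying [7] to $G'[X]$ and $\psi/\psi(X)$ gives $\psi(X)\le1/\varepsilon$, proving $(\dagger)$.

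Put $\eta=1/(6t)$, and let $\mu$ be any rational probability measure on $V(G)$. Replace each vertex by a stable set of size proportional to its measure. The resulting graph has no induced copy of a fixed twin-free graph outside $\mathcal C$. Apply Rödl's theorem, and project the uniform measure on $W$ back to $G$. This gives a probability measure $\nu\le\mu/\delta$ and a graph $G'\in\{G,\overline G\}$ such that $\nu(N_{G'}(v))\le\eta$ for every $v$ in the support of $\nu$.

Take an $\eta$-approximation $x_1,\dots,x_b$ of $\nu$ for the neighbourhoods of $G'$, with $b$ bounded. Let $X$ be the set of vertices adjacent in $G'$ to at most $2\eta b$ terms of this list. Then $\nu(X)=1$, and $\nu(N_{G'}(v))\le3\eta$ for all $v\in X$.

Remove from $X$ the neighbourhoods supplied by $(\dagger)$, leaving a set $D$. Then $\nu(D)\ge1/2$, so $\mu(D)\ge\delta/2$. The set $D$ is a union of at most $t$ small sets. It is also a Boolean combination of boundedly many neighbourhoods in $G$ or $\overline G$.

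Let $\mathcal D$ be the family of sets $D$ obtained as $\mu$ varies. By linear programming duality, some probability distribution on $\mathcal D$ covers each vertex with probability at least $\delta/2$. The dual of $\mathcal D$ has bounded VC-dimension. A $(\delta/2)$-net for it is a bounded subfamily of $\mathcal D$ covering $V(G)$. ∎

### 4.2 Small sets of full cut-rank

Two vertices are *twins* if no other vertex distinguishes them. A twin-free graph has at most one isolated vertex.

**Lemma 4.2.** *For every $s\ge2$ there is $C'$ such that the non-isolated vertices of each twin-free $G\in\mathcal C$ can be coloured with $C'$ colours so that $\rho_G(S)=|S|$ for every monochromatic set $S$ with $|S|\le s$.*

*Proof.* For nonempty $T\subseteq V(G)$, define $h_T(v)=(1_T(v),(A_G1_T)(v))\in\mathbb F_2^2$. Call $h_T$ and its support *short* if the support has size at most $s$. If $\rho_G(S)<|S|$, then some $h_T$ is supported in $S$. So it suffices to avoid monochromatic short supports.

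Since $A_G$ is symmetric, $\sum_v\det(h_T(v),h_{T'}(v))=0$. Hence, if two supports meet in exactly one vertex, the two vectors have the same value there.

Call a non-isolated vertex $v$ *heavy* if it lies in $s$ short supports that pairwise meet only in $v$. Any short support containing $v$ meets one of these only in $v$. Thus all short vectors that are nonzero at $v$ have the same value $p(v)$ there.

Colour the non-isolated, non-heavy vertices greedily with $s$ colours, never completing a monochromatic short support. This is possible, because a vertex at which all $s$ colours were blocked would be heavy.

Partition the heavy vertices according to $p(v)$. No short support lies in the class $p=(0,1)$, since $T\ne\emptyset$. If a short $h_T$ is supported in the class $p=(1,e)$, then the columns indexed by $T$ of $A_G+e\,\mathrm{Id}$ sum to zero. The columns indexed by this class are distinct and nonzero, because $G$ is twin-free and the vertices are not isolated. Lemma 2.2 partitions the class into at most $\lambda$ sets of independent columns, and none of these contains a short support. ∎

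### 4.3 Decomposing along small cuts

The next proof adapts the "titanic" sets of Robertson and Seymour [17].

**Lemma 4.3.** *For every $k\ge1$, every graph $G$ has a $4^k$-decomposition with the following property. Suppose $U$ is a transversal and $Y,Z\subseteq U$ are disjoint sets with $\kappa_G(Y,Z)\le k$. Then some set of cut-rank at most $k$ contains one of $Y,Z$ and at most $4^k$ other vertices of $U$.*

*Proof.* Write $\rho=\rho_G$, $r=2k$ and $M=2^r$. Call a set $Q$ *solid* if, for every $X$,

$$\min\{\rho(X\cup Q),\rho(X\setminus Q)\}\le\rho(X).$$

So a solid set can be moved entirely to one side of a cut without increasing its rank. Singletons are solid.

Starting with singletons, we maintain a partition of $V(G)$ into solid sets of cut-rank at most $r$, and build the tree from the leaves. When at most $M$ parts remain, make them the children of the root. The required property is trivial at the root.

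While more than $M$ parts remain, choose an inclusion-minimal family $\mathcal Q$ of more than $M$ parts whose union $R$ has $\rho(R)\le r$. One exists because $\rho(V(G))=0$. Starting with $R$, repeatedly split a piece into two nonempty unions of members of $\mathcal Q$, whenever both have smaller cut-rank than that piece. This ends with at most $M$ pieces.

Each final piece $Q$ is solid. Given $X$, first modify it inside $Q$, without increasing its rank, so that it splits no old part in $Q$. Since $Q$ was not split further, either $\rho(Q\cap X)\ge\rho(Q)$ or $\rho(Q\setminus X)\ge\rho(Q)$. Submodularity gives $\rho(X\cup Q)\le\rho(X)$ in the first case. Applied to the complement of $X$, it gives $\rho(X\setminus Q)\le\rho(X)$ in the second.

Replace $\mathcal Q$ by the pieces, making each piece the parent of the old parts it contains. The number of parts decreases. A set of cut-rank at most $r$ has at most $M$ distinct outside neighbourhoods, so we obtain an $M$-decomposition.

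Let $U$ be a transversal at a node created from $\mathcal Q$, and take a cut of rank at most $k$ separating $Y$ from $Z$. Move each member of $\mathcal Q$ that avoids $Y\cup Z$ to one side, obtaining a set $X_1$ that still separates $Y$ from $Z$. Then move the remaining members of $\mathcal Q$, obtaining $X_2$. Both sets have cut-rank at most $k$. Two applications of submodularity give

$$\rho(R\cap X_2)+\rho(R\setminus X_2)\le\rho(R)+2\rho(X_2)\le2r.$$

One of these two sets has cut-rank at most $r$. By minimality of $\mathcal Q$, it is all of $R$ or consists of at most $M$ parts. In either case, one side of $X_2$ contains at most $M$ members of $\mathcal Q$. Each vertex of $U\setminus(Y\cup Z)$ lies in its own member of $\mathcal Q$, which avoids $Y\cup Z$. So the corresponding side of $X_1$ is the required set. ∎

### 4.4 Turning connectivity into one vertex

The rank argument below follows the usual proof of Tutte's linking theorem; compare [11, 16].

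**Lemma 4.4.** *Let $X_1,X_2\subseteq S\subseteq V(G)$, and let $Y,Z$ be disjoint subsets of $V(G)\setminus S$. Suppose every vertex of $Y$ is odd on $X_1$, every vertex of $Z$ is odd on $X_2$, and $\kappa_{G-S}(Y,Z)>2^{|S|+1}$. Then some vertex-minor of $G$ consists of $G[S]$ and one further vertex that is odd on both $X_1$ and $X_2$.*

*Proof.* Take a counterexample with the fewest vertices, and put $k=2^{|S|+1}+1$. No vertex outside $S$ is odd on both sets. Enlarge $Y$ and $Z$ to contain all vertices outside $S$ that are odd on $X_1$ and $X_2$, respectively. Let $W$ be the set of remaining vertices outside $S$. By minimality, $\kappa_{G-S-w}(Y,Z)<k$ for each $w\in W$.

Let $B$ be any matrix of $G-S$. We claim that

$$\operatorname{rk}B[R,C]\ge k+|R\cap C|\tag{6}$$

whenever $R\cup C=V(G)\setminus S$ and $Y\cap C=Z\cap R=\emptyset$.

Use induction on $|R\cap C|$. The disjoint case is the hypothesis. Otherwise choose $w\in R\cap C\subseteq W$. There is a partition $(R',C')$ of $V(G-S-w)$ with $Y\subseteq R'$, $Z\subseteq C'$ and $\operatorname{rk}B[R',C']\le k-1$. The induction hypothesis applies to both terms on the right of (1), and their sum is at least $2k+|R\cap C|-1$. This proves (6).

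Suppose distinct $w,w'\in W$ have the same neighbours in $S$, and eliminate them. By (E), this preserves $G[S]$ and the parities on $X_1$ and $X_2$ of all remaining vertices outside $S$. By the Schur complement rank formula, each cut of the new graph minus $S$ that separates $Y$ from $Z$ has rank $\operatorname{rk}B[R,C]-2$, for suitable $B,R,C$ with $R\cap C=\{w,w'\}$. This is at least $k$ by (6), contradicting minimality.

Hence $|W|\le2^{|S|}$, and so $\operatorname{rk}A_G[Y,Z]\ge k-|W|>2^{|S|}$. Therefore some $y,y'\in Y$ have the same neighbours in $S$ but are distinguished by some $z\in Z$. Eliminate $y,y'$. By (E), the graph $G[S]$ is unchanged, and the neighbourhood of $z$ in $S$ becomes $(N(z)\triangle N(y))\cap S$. Now $z$ is odd on both sets, a contradiction. ∎

## 5. Proof of Theorem B

Suppose that $\mathcal C$ is a proper vertex-minor-closed class that is not tame. Let $\operatorname{Ex}(F)$ denote the class of graphs with no vertex-minor isomorphic to $F$.

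**Step 1: a limit class.** Enumerate all graphs as $F_1,F_2,\dots$, and put $\mathcal C_0=\mathcal C$. Let $\mathcal C_i=\mathcal C_{i-1}\cap\operatorname{Ex}(F_i)$ if this class is not tame, and $\mathcal C_i=\mathcal C_{i-1}$ otherwise. No $\mathcal C_i$ is tame. The class $\mathcal H=\bigcap_i\mathcal C_i$ is proper and vertex-minor-closed, and has these properties:

- **(a)** If $F\in\mathcal H$, then $\mathcal C_i\cap\operatorname{Ex}(F)$ is tame for all large $i$.
- **(b)** A finite family of graphs that meets every $\mathcal C_i$ meets $\mathcal H$.

Bouchet [3] proved that a graph is a circle graph exactly when it has none of three specific graphs as a vertex-minor. Every $\mathcal C_i$ contains a non-circle graph, so by (b), $\mathcal H$ does too. We will contradict Theorem C by showing that $\mathcal H$ is closed under disjoint unions and has the extension property.

**Step 2: disjoint unions.** Let $F,F'\in\mathcal H$, and let $i$ be large. By (a), there is $n$ such that every graph in $\mathcal C_i\setminus\mathcal K_n$ has both $F$ and $F'$ as vertex-minors. Let $C$ be the constant of Lemma 4.1, and choose $G\in\mathcal C_i\setminus\mathcal K_n^{(C^2)}$.

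By Lemma 4.1, $G$ has a pure pair $(X,X')$ with neither side inducing a graph in $\mathcal K_n^{(C)}$. By the same lemma, $G[X]$ has a pure pair $(X_1,X_2)$ with neither side inducing a graph in $\mathcal K_n$.

If either pair is anticomplete, then $\mathcal C_i$ contains a disjoint union of two graphs outside $\mathcal K_n$. If both are complete, locally complement at a vertex of $X'$. The graph induced on $X_1\cup X_2$ becomes the disjoint union of $\overline{G[X_1]}$ and $\overline{G[X_2]}$. Neither lies in $\mathcal K_n$, which is closed under complementation.

In either case $F+F'\in\mathcal C_i$. This holds for all large $i$, so $F+F'\in\mathcal H$.

**Step 3: well-connected copies.** Let $F\in\mathcal H$ and $k\ge1$, and put $q=k+4^k+1$. We claim that every $\mathcal C_i$ contains a graph $G$ with $F$ as an induced subgraph such that:

- **(i)** $\rho_G(V(F))=|V(F)|$;
- **(ii)** $\kappa_G(Y,Z)>k$ for all disjoint $Y,Z\subseteq V(F)$ with $|Y|,|Z|\ge q$.

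We may assume that $i$ is large, so that $\mathcal C_i\cap\operatorname{Ex}(F)\subseteq\mathcal K_n$ for some $n$. Take $C'$ from Lemma 4.2 with $s=\max(2,|V(F)|)$, and put $\mathcal P=\mathcal K_n^{(C'+1)}$.

Choose $G\in\mathcal C_i$ outside the tame class $D_{4^k}(D_1(\mathcal P))$. Its decomposition from Lemma 4.3 has a transversal $U$ with $G[U]\notin D_1(\mathcal P)$.

The class $D_1(\mathcal P)$ contains $\mathcal P$. It is also closed under adding a twin, since we can replace a leaf by a node with two leaves. So repeatedly deleting twins from $G[U]$ leaves a twin-free graph $G[U_1]\notin\mathcal P$.

Apply Lemma 4.2 to $G[U_1]$. At most one vertex is uncoloured, so some colour class $U_2$ induces a graph outside $\mathcal K_n$. Thus $F$ is a vertex-minor of $G[U_2]$, and we regard $V(F)$ as a subset of $U_2$. Every $S\subseteq V(F)$ satisfies $\rho_{G[U_1]}(S)=|S|$, which gives (i).

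Suppose (ii) fails. By Lemma 4.3 and symmetry, some set of cut-rank at most $k$ contains $Y$ and at most $4^k$ other vertices of $U$. Then

$$|Y|=\rho_{G[U_1]}(Y)\le k+4^k<q,$$

a contradiction. Finally, perform in $G$ the local complementations that make $F$ an induced subgraph. They preserve cut-rank, and hence (i) and (ii). This proves the claim.

**Step 4: the extension property.** Let $F\in\mathcal H$, and let $X\subseteq V(F)$ be nonempty. In a graph satisfying (i), the rows indexed by $X$ have nonzero sum outside $V(F)$, so some outside vertex is odd on $X$. There are finitely many one-vertex extensions of $F$. By (b), one of them lies in $\mathcal H$ and has its new vertex odd on $X$.

Now put $S=V(F)$, and let $X_1,X_2\subseteq S$ be nonempty. Set $k=2^{|S|+1}+|S|$ and $q=k+4^k+1$. Apply the preceding paragraph $2q$ times. We obtain $F^+\in\mathcal H$ consisting of $F$, a set $Y$ of $q$ vertices odd on $X_1$, and a disjoint set $Z$ of $q$ vertices odd on $X_2$.

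Apply Step 3 to $F^+$ and $k$. For every $i$ we get $G\in\mathcal C_i$ containing $F^+$ as an induced subgraph, with

$$\kappa_{G-S}(Y,Z)\ge\kappa_G(Y,Z)-|S|>2^{|S|+1}.$$

By Lemma 4.4, $\mathcal C_i$ contains a one-vertex extension of $F$ whose new vertex is odd on both $X_1$ and $X_2$. By (b), so does $\mathcal H$.

Thus $\mathcal H$ satisfies the hypotheses of Theorem C and contains a non-circle graph. This contradiction proves Theorem B, and with it Theorem A. ∎

**Remark.** The proof gives no explicit value for the exponent $d$. It uses local complementation throughout, and does not settle the corresponding question of [14] for pivot-minors.
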